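# A converse to the stability theorem of Walters and Chung–Lee

Claude

*Autonomous unpublished manuscript*

**Abstract.** Expansiveness and shadowing imply topological stability. We prove that a topologically stable homeomorphism of a closed topological manifold of dimension at least five is expansive on its nonwandering set. This settles, in those dimensions, a conjecture recorded by Aoki and Hiraide, and makes the stability theorem an equivalence for chain recurrent homeomorphisms of these manifolds. For actions of arbitrary finitely generated groups, we weaken expansiveness to a condition that is also necessary on the Cantor set.

## 1. Introduction

Let a group $\Gamma$, with a fixed finite generating set, act on a compact metric space $X$.

- The action is *expansive* if, for some $c>0$, the inequality $\sup_s d(sx,sy)\le c$ implies $x=y$.
- A *$\delta$-pseudo-orbit* is a family $(x_s)_{s\in\Gamma}$ with $d(ax_s,x_{as})<\delta$ for all $s$ and all generators $a$. A point $x$ *$\varepsilon$-traces* a family $(x_s)$ if $d(sx,x_s)\le\varepsilon$ for all $s$. The action has *shadowing* (the pseudo-orbit tracing property) if for every $\varepsilon>0$ there is $\delta>0$ such that all $\delta$-pseudo-orbits are $\varepsilon$-traced.
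- The action is *topologically stable* if, for every $\varepsilon>0$, each action that is sufficiently close to it on the generators admits a continuous equivariant map to it within $\varepsilon$ of the identity.

A homeomorphism is an action of $\mathbb Z$. We write $\Omega(f)$ and $CR(f)$ for its nonwandering and chain recurrent sets.

### Previous results

Walters [W] proved that an expansive homeomorphism with shadowing is topologically stable. Chung and Lee [CL, Theorem 2.8] extended this to finitely generated groups, and Meyerovitch [Me] to countable groups. Ceccherini-Silberstein, Coornaert and Phung [CCP] extended it to monoid actions on compact Hausdorff spaces. All these theorems assume expansiveness.

Shadowing is necessary on closed smooth manifolds of dimension at least two [W], and for homeomorphisms of the Cantor set [K]. The necessity of expansiveness is the subject of the following conjecture; see [AH, Remark 2.4.12] and [K, §1].

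> **Conjecture.** A topologically stable homeomorphism of a closed topological manifold is expansive on its nonwandering set.

It holds on the circle [Y]. It also holds in the $C^1$-interior of the set of topologically stable diffeomorphisms, which consists of structurally stable ones [Mo]. Its analogue on the Cantor set is false [K]. I know of no earlier proof in any dimension greater than one.

### New results

**Theorem A.** *Let $f$ be a homeomorphism of a closed topological manifold $M$ of dimension at least five.*

1. *If $f$ is topologically stable, then $f$ is expansive on $\Omega(f)=CR(f)$.*
2. *If $CR(f)=M$, then $f$ is topologically stable if and only if it is expansive and has shadowing.*

Part 2 covers transitive homeomorphisms and those preserving a probability measure of full support. An expansive homeomorphism of a torus with shadowing is conjugate to a hyperbolic automorphism [Hi]. Hence, for $n\ge5$, a transitive or volume-preserving homeomorphism of $\mathbb T^n$ is topologically stable exactly when it is conjugate to such an automorphism.

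The main ingredient is a local form of the next theorem, which assumes no stability.

**Theorem B.** *Let $f$ be any homeomorphism of such a manifold, and let $\delta>0$. There is a finite open cover $\mathcal U$ such that, for every $H>h(f,\mathcal U)$, some homeomorphism within $\delta$ of $f$ has topological entropy at most $H$.*

Thus a perturbation can remove the entropy at all sufficiently small scales. A topologically stable map is a factor of its perturbations, so its entropy is attained at a fixed scale. We deduce expansiveness from this.

The last result is elementary, but holds for all finitely generated groups. Call an action *approximately expansive* if for every $\varepsilon>0$ there are $\eta>0$ and a continuous equivariant map $\varphi:X\to X$, within $\varepsilon$ of the identity, such that
$$\sup_s d(sx,sy)\le\eta\quad\Longrightarrow\quad\varphi(x)=\varphi(y).$$
Expansiveness is the case $\varphi=\mathrm{id}$.

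**Theorem C.** *An approximately expansive action of a finitely generated group with shadowing is topologically stable. If $X$ is a Cantor set, the converse holds.*

This paper does not settle the conjecture in dimensions two, three and four.

## 2. Topological tools

In §§2–5, $M$ is a closed topological manifold of dimension $n\ge5$, with a metric $d$. Maps are compared in the uniform distance. A *near-homeomorphism* is a uniform limit of homeomorphisms. A *cell* is an open subset of $M$ homeomorphic to $\mathbb R^n$.

For small $r>0$, fix $\rho(r)\ge3r$, with $\rho(r)\to0$ as $r\to0$, such that every set of diameter at most $3r$ lies in a cell of diameter less than $\rho(r)$.

We use three published theorems.

- **Sullivan** [S, TV]. The manifold $M$ has a Lipschitz structure, and bi-Lipschitz homeomorphisms are dense in $\mathrm{Homeo}(M)$.
- **Brown** [B, An]. Let $g:M\to M$ be a near-homeomorphism, and let $M_g\subset M^{\mathbb Z}$ be the space of its bi-infinite orbits. The projection $M_g\to M$, $x\mapsto x_0$, is a near-homeomorphism.
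- **McMillan's criterion** [DV, §3.2]. Let $A\subset\mathbb R^n$, $n\ge5$, be compact and contractible. Suppose each neighbourhood $U$ of $A$ contains a neighbourhood $V$ such that all loops in $V\setminus A$ contract in $U\setminus A$. Then $A$ is cellular. In particular, a homeomorphism supported in any given neighbourhood of $A$ can make $A$ arbitrarily small.

**Lemma 1.** *Let $f$ be topologically stable and let $\varepsilon>0$. For every near-homeomorphism $g$ sufficiently close to $f$, there is a factor map $k$ from the shift on $M_g$ onto $(M,f)$ with $d(k(x),x_0)\le\varepsilon$.*

*Proof.* As in Barge–Martin [BM], approximate the projection by a homeomorphism $M_g\to M$. It conjugates the shift to a homeomorphism as close to $g$ as we wish. Apply stability to that homeomorphism. The resulting semiconjugacy is onto, because a map close to the identity is homotopic to it and has mod 2 degree one on each component. ∎

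### General position

A compact set is *tame* if it can be covered by finitely many pairwise disjoint cells of arbitrarily small diameter. It is *negligible* if every map to $M$ from a compact metric space of dimension at most two can be approximated by maps missing it. Both notions are invariant under $\mathrm{Homeo}(M)$. Tame sets are negligible: first miss one point in each cell, then push radially away from these points.

We use the standard fact that, for $Y$ compact metric with $\dim Y\le2$, a generic map $Y\to M$ is an embedding with negligible image. The embedding assertion is the Menger–Nöbeling theorem. In a chart, any such map can be approximated by maps into finite unions of rational triangles, and, since $n\ge5$, also by maps missing a given triangle. So a generic image misses all rational triangles, and is therefore negligible. One may work chart by chart because a small change of a map on a closed subset extends to a small change on its whole domain.

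**Lemma 2.** *Let $g\in\mathrm{Homeo}(M)$, and let $B$ be a countable union of negligible sets containing all periodic points of $g$. Let $Y$ be compact metric with $\dim Y\le2$, and let $Y_0\subset Y$ be closed. Every map $Y\to M$ can be approximated, without changing it on $Y_0$, by a map $\iota$ such that:*

- *$\iota$ is injective on $Y\setminus Y_0$;*
- *$E=\iota(Y\setminus Y_0)$ is a countable union of negligible sets;*
- *$E$ misses $B$ and every $g^kE$ with $k\ne0$.*

*Proof.* Exhaust $Y\setminus Y_0$ by compact sets $Y_1$. Restriction to $Y_1$ is an open map on the space of maps with the prescribed values on $Y_0$. By Baire's theorem, it remains only to show that the open condition $\iota(Y_1)\cap g^k\iota(Y_1)=\emptyset$ is dense.

First make $\iota(Y_1)$ miss $B$, and hence $\mathrm{Fix}(g^k)$. Cover $Y_1$ by finitely many closed sets so small that $\iota(Y')\cap g^k\iota(Y'')=\emptyset$ whenever two of them, $Y'$ and $Y''$, meet. For each disjoint pair in turn, make $\iota(Y'')$ negligible and then move $\iota|_{Y'}$ off $g^k\iota(Y'')$. ∎

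The next lemma adapts the fitting idea of Smale and Shub–Sullivan [SS] to manifolds without a triangulation. Compare the results on generic chain recurrent sets in [AHK].

**Lemma 3.** *For generic $g\in\mathrm{Homeo}(M)$, the set $CR(g)$ is tame.*

*Proof.* We work in Lipschitz charts, and begin with two observations.

(a) *If $Z\subset(M\times M)^p$ is compact and has Hausdorff dimension less than $pn$, then the tuples of homeomorphisms $(\alpha_1,\dots,\alpha_p)$ whose product of graphs misses $Z$ form an open dense set.*

Openness is clear. For density near a given tuple, it suffices to treat a small piece of $Z$ near the product of graphs, and we may take the $\alpha_i$ bi-Lipschitz. In charts, the map $(x_i,y_i)_i\mapsto(y_i-\alpha_ix_i)_i$ sends this piece to a null subset of $\mathbb R^{pn}$. Choose a small vector outside that subset, and compose the $\alpha_i$ with the corresponding cut-off translations.

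(b) *Let $C=[-1,1]^n$ in a chart. There are Lipschitz near-homeomorphisms $P,Q$ of $M$, arbitrarily close to the identity, and compact polyhedra $K^k$ of dimension $k$, for $0\le k\le n$, such that each $z\in C$ has an "index" $k$ with $Pz\in K^{n-k}$ and $Qz\in K^k$.*

Divide $[-1,1]$ into short intervals. Take nondecreasing piecewise linear maps $p,q:\mathbb R\to\mathbb R$, close to the identity and equal to it outside $[-2,2]$, with $p$ constant on each even interval and $q$ constant on each odd one. Let $K^k$ consist of the points of $[-2,2]^n$ with at least $n-k$ coordinates among these constant values.

Define $P$ by applying $p$ to one coordinate at a time, interpolating linearly with the identity by a cut-off function of the other coordinates. Each of these maps is monotone along parallel lines, hence a near-homeomorphism. Define $Q$ from $q$ in the same way. On $C$ they act coordinatewise, which proves (b).

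Now choose cubes $C_1,\dots,C_m$ whose interiors cover $M$. Let $S$ be the intersection of one cube with a rational coordinate hyperplane. A compact set missing all such $S$ is tame: it is zero-dimensional, splits into clopen pieces interior to single cubes, and is then covered by disjoint open cubes of fine grids. The condition $CR(g)\cap S=\emptyset$ is open, so it suffices to prove that it is dense.

Put $C_{m+i}=C_i$ for $1\le i\le m$, and choose $P_j,Q_j,K_j^k$ by (b) for $1\le j\le2m$. Put $C_0=\emptyset$ and $P_0=Q_0=\mathrm{id}$. Take homeomorphisms $\alpha_0,\dots,\alpha_{2m-1}$ near the identity and $\alpha_{2m}$ near $g$. Extend all these data with period $2m+1$, and consider sequences $(z_j)_{j\in\mathbb Z}$ satisfying
$$d(\alpha_jQ_jz_j,\;P_{j+1}z_{j+1})<\gamma.\tag{1}$$

Call $j$ *good* if $z_j\in C_j$, and then choose an index $k_j$ for $z_j$. If all errors are small, $z_0,\dots,z_{2m}$ lie in a single cube, and likewise in every period. So consecutive good integers $j<j'$ satisfy $l:=j'-j\le2m$. In particular, $\alpha_j,\dots,\alpha_{j'-1}$ can be varied independently.

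The tuple $(Q_iz_i,P_{i+1}z_{i+1})_{j\le i<j'}$ lies in a Lipschitz image of
$$K_j^{k_j}\times M^{l-1}\times K_{j'}^{n-k_{j'}},$$
which has dimension $ln+k_j-k_{j'}$. Requiring an intermediate $z_i$ to lie in $S$ lowers this dimension by one. There are finitely many cases modulo the period. By (a) and compactness, we can therefore choose the $\alpha_j$, and then $\gamma$, so that (1) forces $k_{j'}\le k_j$, with strict inequality if an intermediate $z_i$ lies in $S$. Hence $z_i\in S$ for at most $n$ multiples $i$ of $2m+1$.

Approximate $P_j,Q_j$ closely by homeomorphisms $P'_j,Q'_j$, with $P'_0=Q'_0=\mathrm{id}$. Let $g'$ be the composition of the maps $(P'_{j+1})^{-1}\alpha_jQ'_j$ for $j=0,\dots,2m$. It is close to $g$, and its sufficiently fine pseudo-orbits yield solutions of (1). They visit $S$ at most $n$ times, so $CR(g')\cap S=\emptyset$. ∎

We shall pass to a limit twice, in the following way. It is essential that $\gamma$ is chosen before $r'$.

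**Lemma 4.** *For small $r>0$, let $\mathcal G(r)$ be a class of homeomorphisms and $\mathcal P(r)$ a class of continuous self-maps of $M$. Suppose that for every $g\in\mathcal G(r)$ there is $\gamma>0$ such that, for every $0<r'\le r/2$, some $g'\in\mathcal G(r')$ satisfies:*

- *$d(g,g')\le2\rho(r)$;*
- *every continuous map within $\gamma$ of $g'$ belongs to $\mathcal P(r)$.*

*Then each $g_0\in\mathcal G(r_0)$ is within $3\rho(r_0)$ of a near-homeomorphism belonging to $\mathcal P(r_j)$ for a sequence $r_j\to0$.*

*Proof.* Given $g_j\in\mathcal G(r_j)$, take its constant $\gamma_j$. Choose $r_{j+1}\le r_j/2$ with
$$2\rho(r_{j+1})\le2^{-j-1}\min(r_0,\gamma_0,\dots,\gamma_j),$$
and then choose $g_{j+1}$. The sequence converges uniformly, and its limit is within $\gamma_j$ of $g_{j+1}$ for every $j$. ∎

## 3. Two consequences of stability

In this section $f$ is topologically stable. For finite $F\subset M$, let $X(F,\delta)\subset F^{\mathbb Z}$ be the shift of finite type consisting of the $\delta$-pseudo-orbits of $f$ in $F$.

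**Proposition 5.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for every finite $F$, there is a continuous equivariant map $\pi:X(F,\delta)\to(M,f)$ with $d(\pi\sigma,\sigma_0)\le\varepsilon$. In particular, $f$ has shadowing.*

*Proof.* We first show that if $Y$ is tame and a continuous map $\beta:Y\to M$ moves points by less than $r$, then $\beta$ extends to a near-homeomorphism within $3\rho(r)$ of the identity.

Given $r'>0$, cover $Y$ by very small disjoint cells. Choose a point $y\in Y$ in each, and join it to $\beta(y)$ by a path in a cell of diameter less than $\rho(r)$. Perturb the paths to be disjoint. Inside each small cell, contract its part of $Y$ towards the start of its path. Then carry the starting points to the endpoints by homeomorphisms supported in disjoint connected neighbourhoods of the paths. The result is a homeomorphism $\theta$ within $2\rho(r)$ of the identity, with $d(\theta|_Y,\beta)<r'$.

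Repeat with $\theta Y$ and $\beta\theta^{-1}$, using rapidly decreasing errors. The compositions converge to the required extension.

Now choose an embedding $\iota:X(F,\delta)\to M$ with tame image and with $\iota(\sigma)$ very close to $\sigma_0$. For example, use Cantor subsets of short disjoint segments in charts. Write $\mathsf s$ for the shift. The map $f\iota(\sigma)\mapsto\iota(\mathsf s\sigma)$ moves points by less than $2\delta$. Extending it and composing with $f$ gives a near-homeomorphism $g$ within $3\rho(2\delta)$ of $f$, with $g\iota=\iota\mathsf s$.

For small $\delta$, Lemma 1 applies with accuracy $\varepsilon/2$, and we set $\pi(\sigma)=k\big((\iota\mathsf s^i\sigma)_i\big)$. Shadowing follows by approximating pseudo-orbits by sequences in a fine finite net. ∎

In the smooth setting, the next statement goes back to Hurley [Hu].

**Proposition 6.** *The map $f$ has finitely many chain components.*

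*Proof.* Fix a small $r_0$. Call a periodic $r$-pseudo-orbit an *$r$-cycle*. Choose $r_0$-cycles of $f$ through the points of a fine finite net of $CR(f)$, and let $K$ be their number.

Say that a continuous map has property $Q(r)$ if it has $K$ $r$-cycles such that every forward orbit comes at distance less than $r$ from one of them. This is an open condition by compactness, and $f$ has $Q(r_0)$. We verify the hypothesis of Lemma 4, with $\mathcal G(r)$ defined by $Q(r)$ and $\mathcal P(r)$ by $Q(2\rho(r))$.

Let $g$ have $Q(r)$. After an arbitrarily small perturbation, $CR(g)$ is tame. Choose $\gamma\in(0,r)$ so that every forward $2\gamma$-pseudo-orbit of $g$ comes within $r$ of $CR(g)$.

Let $r'\le r/2$. Choose $T$ so that every $g$-orbit segment of length $T$ comes within $r'/4$ of $CR(g)$. Each chain component comes within $r$ of one of the cycles. By splicing in fine closed chains within chain components, we obtain $K$ $3r$-cycles whose union contains an $r'/4$-net of $CR(g)$.

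For each step $x_i,x_{i+1}$ of these cycles, join $gx_i$ to $x_{i+1}$ by a path in a cell of diameter less than $\rho(r)$. Perturb the paths by Lemma 2, and call their new endpoints $p_i,q_i$. The paths have disjoint connected neighbourhoods in these cells whose union $Z$ satisfies $Z\cap g^jZ=\emptyset$ for $1\le j\le T$. Take a homeomorphism $\theta$ supported in these neighbourhoods with $\theta p_i=q_i$, and put $g'=\theta g$.

If the paths were perturbed little enough, the points $g^{-1}p_i$ form $K$ $r'$-cycles of $g'$, and each is within $r'/4$ of $x_i$. Every forward $g'$-orbit contains a $g$-orbit segment of length $T$. So $g'$ has $Q(r')$.

Let $G$ be within $\gamma$ of $g'$. A forward $G$-orbit either contains a point of $g^{-1}Z$ or is a $2\gamma$-pseudo-orbit of $g$. In both cases it comes within $\rho(r)+2r<2\rho(r)$ of the new cycles. Thus $G$ has $Q(2\rho(r))$.

Lemma 4 gives a near-homeomorphism $g_\infty$, close to $f$, with $Q(s_j)$ for some sequence $s_j\to0$. Among any $K+1$ of its chain components, two come within $s_j$ of a common $s_j$-cycle for infinitely many $j$, and so coincide. Hence $g_\infty$ has at most $K$ chain components. So does the shift on $M_{g_\infty}$, whose chain components are the inverse limits of those of $g_\infty$. By Lemma 1, $f$ is a factor of this shift, so it has at most $K$ chain components too. ∎

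## 4. Removing small-scale entropy

Let $R\subset M\times M$ be a closed relation, $N\subset M$ a compact set, and $\mathcal U$ a finite cover of $M$. Let $n_T(R,\mathcal U,N)$ be the least number of sets $U_0\times\dots\times U_{T-1}$, with $U_i\in\mathcal U$, needed to cover
$$\{(x_0,\dots,x_{T-1})\in N^T:(x_i,x_{i+1})\in R\text{ for }0\le i<T-1\}.$$
We call these products *words* and these sequences *$R$-segments in $N$*. By submultiplicativity,
$$h(R,\mathcal U,N):=\lim_T\tfrac1T\log n_T=\inf_T\tfrac1T\log n_T.$$
Maps are identified with their graphs. If $\mathcal U$ is open, compactness shows that an inequality $h(R,\mathcal U,N)<H$ persists for all closed relations contained in some neighbourhood of $R$.

**Lemma 7.** *Let $g\in\mathrm{Homeo}(M)$, let $\mathcal U$ be a finite open cover, and put $\Sigma=CR(g)\cap\bigcap_{i\in\mathbb Z}g^iN$.*

1. *We have $h(g,\mathcal U,N)=h(g,\mathcal U,\Sigma)$.*
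2. *Suppose $\Sigma$ is zero-dimensional and this number is less than $H$, where $H>0$. Then $\Sigma$ has a finite clopen partition $\{\Sigma_u\}$ refining $\mathcal U$ whose transition graph has entropy less than $H$. The graph has an edge $uv$ when $\Sigma_{uv}:=\Sigma_u\cap g^{-1}\Sigma_v$ is nonempty.*

*Proof.* If $\Sigma$ is empty, there are no long segments in $N$ and both statements are trivial.

(1) Let $H'>h(g,\mathcal U,\Sigma)$. For some $\ell$, at most $e^{H'\ell}$ words cover all segments of length $\ell$ starting in an open neighbourhood $O$ of $\Sigma$. Every invariant probability measure carried by $N$ is carried by $\Sigma$. So, given $\kappa>0$, every sufficiently long segment in $N$ spends at most a fraction $\kappa$ of its time outside $O$.

Parse a segment of length $T$ greedily into $\ell$-blocks starting in $O$ and at most $\kappa T+\ell$ single times. The exponential cost of specifying the positions and symbols of these single times tends to zero with $\kappa$. Hence $h(g,\mathcal U,N)\le H'$. The opposite inequality in (1) is clear.

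(2) Choose $H'$ strictly between $h(g,\mathcal U,\Sigma)$ and $H$. Choose $q$ so large that $n_\ell(g,\mathcal U,\Sigma)\le e^{H'\ell}$ for $\ell\ge q$, and that the shift of subsets of $\mathbb Z$ with gaps at least $q$ has entropy less than $H-H'$. Fix a clopen partition $\mathcal A$ of $\Sigma$ refining $\mathcal U$.

We use Krieger's marker construction. Let $B_1,B_2,\dots$ be the cylinders of the $\mathcal A$-names of length $2q$ with no period less than $q$. Starting with $F_0=\emptyset$, put
$$F_j=F_{j-1}\cup\Big(B_j\setminus\bigcup_{|i|<q}g^iF_{j-1}\Big).$$
Call visits to the final clopen set *markers*. Markers are at least $q$ apart. If no marker is at distance less than $q$ from time $i$, then the name on $[i,i+2q)$ has a period less than $q$.

A string $w_0\dots w_{2q-2}$ has at most one extension by one symbol with a period less than $q$. Indeed, two such periods $p,p'$ give
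$$w_{2q-1-p}=w_{2q-1-p-p'}=w_{2q-1-p'}.$$
So an interval with no interior marker has at most $|\mathcal A|^{3q}$ possible names, whatever its length. Choose $L\ge q$ with $|\mathcal A|^{3q}\le e^{H'L}$.

Label each time along an orbit by a member of $\mathcal U$ containing the current point, as follows.

- On a block of length $\ell\le L$ between consecutive markers, use a word from a fixed minimal covering list. Choose it as a locally constant function of the block's starting point.
- At all other times, use a fixed member of $\mathcal U$ containing the current element of $\mathcal A$.

This labelling is continuous and equivariant. Each complete block of length $\ell$ has at most $e^{H'\ell}$ labellings, and incomplete end blocks have boundedly many. The resulting subshift therefore has entropy less than $H$. Partition $\Sigma$ according to its label strings of a sufficiently large fixed length. ∎

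An *$r$-cover for $g$* is a finite cover of $M$ by **connected** open sets $U$ with $\operatorname{diam}U<r$ and $\operatorname{diam}gU<r$. Fix a nonempty compact set $\Lambda$, and write $N_a$ for its closed $a$-neighbourhood.

**Proposition 8.** *Let $f\in\mathrm{Homeo}(M)$ and $a>0$. Let $r_0\le a/2$ be small, and let $\mathcal U_0$ be an $r_0$-cover for $f$. For every $H>\max\{0,h(f,\mathcal U_0,N_{2a})\}$, there is a near-homeomorphism $G$ within $3\rho(r_0)$ of $f$ such that the shift on $M_G\cap N_a^{\mathbb Z}$ has entropy at most $H$.*

*Proof.* Let $\mathcal G(r)$ consist of the homeomorphisms $g$ that have an $r$-cover $\mathcal U$ with $h(g,\mathcal U,N_{a+2r})<H$. Let $\mathcal P(r)$ consist of the continuous maps $G$ with $h(G,\mathcal U,N_a)<H$ for some finite open cover $\mathcal U$ of mesh less than $r$. It suffices to verify the hypothesis of Lemma 4, since covers with mesh tending to zero compute the entropy.

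Take $g\in\mathcal G(r)$ with its cover $\mathcal U$, and put $N=N_{a+2r}$. After a perturbation smaller than $r$ that preserves these conditions, $CR(g)$ is tame. Take $\Sigma$ and its partition from Lemma 7, with $\Sigma_u\subset U_u\in\mathcal U$.

We shall shrink each $\Sigma_u$ by a conjugation, and then reconnect the pieces of the resulting cover by pushing along thin discs. Steps 1 and 2 construct sets, independent of $r'$, near which all these changes take place.

**Step 1: cones.** Since $U_u$ is connected and $\Sigma_u$ is zero-dimensional, the inclusion $\Sigma_u\to U_u$ extends over the cone on $\Sigma_u$. Apply Lemma 2 to the disjoint union of these cones, relative to their bases, with $B=CR(g)$. We obtain disjoint embedded cones $A_u\subset U_u$. Each is a compact countable union of negligible sets, hence negligible by Baire's theorem.

Put $A=\bigcup A_u$ and $A^\circ=A\setminus\Sigma$. For $x\in\Sigma$, let $a_x$ be the cone arc from $x$ to the apex.

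For an edge $uv$, the arcs $g(a_x)\cup a_{gx}$, for $x\in\Sigma_{uv}$, form a copy $S_{uv}$ of the suspension of $\Sigma_{uv}$. It lies in $gU_u\cup U_v$, and hence in a cell $C_{uv}$ of diameter less than $\rho(r)$. Extend its inclusion to a map of the two-dimensional cone on $S_{uv}$ into $C_{uv}$.

Apply Lemma 2 to the disjoint union of these new cones, relative to their bases, with $B=CR(g)\cup\bigcup_kg^kA$. Write their images as $\Delta_{uv}=S_{uv}\sqcup\Delta^\circ_{uv}$, and let $\Delta$ and $\Delta^\circ$ be the unions over all edges. Then $\Delta=\Sigma\cup A^\circ\cup gA^\circ\cup\Delta^\circ$, and
$$\text{the sets }\ \Sigma,\quad g^kA^\circ,\quad g^kΔ^\circ\quad(k\in\mathbb Z)\ \text{ are pairwise disjoint.}\tag{2}$$

**Step 2: choosing $\gamma$.** Define a closed relation $R$ by three successive operations: an optional jump within one $A_u$; an application of $g$ followed by an optional jump within one $\Delta_{uv}$; and another optional jump within one $A_u$.

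By (2), $\Delta_{uv}$ meets $gA_w$ only if $w=u$, and meets $A_w$ only if $w=v$. Also, $g^k(\Delta\setminus A)$ misses $\Delta$ for all $k\ge1$. Consequently, along an $R$-segment:

- if $x_{i+1}\notin\Delta$, then $x_{i+1}=gx_i$;
- if $x_i\in A_u$, then either $x_{i+1}\in A_v$ for an edge $uv$, or $x_{i+1}\in\Delta\setminus A$;
- if $x_i\in\Delta\setminus A$, then the segment follows $g$ from $x_i$ onwards.

So every $R$-segment consists of a $g$-segment, a stretch in $A$ following a path in the graph, and another $g$-segment. Any of the three may be empty. There are at most $(T+1)^2$ ways to divide a segment of length $T$ into these parts. Since $A_u\subset U_u$, we obtain $h(R,\mathcal U,N)<H$.

Choose $\gamma>0$ so that this inequality holds for every closed relation in the $2\gamma$-neighbourhood of $R$, using the maximum metric on $M\times M$.

By compactness, there are disjoint open neighbourhoods $O_u\subset U_u$ of the $A_u$, and open neighbourhoods $O_{uv}\subset C_{uv}$ of the $\Delta_{uv}$, with the following property. Let $\psi$ be a product of homeomorphisms supported in the $O_u$. Let $\theta$ be a homeomorphism such that, whenever $\theta y\ne y$, both points lie in a common $O_{uv}$. Then the graph of
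$$g'=\psi\theta g\psi^{-1}$$
lies within $\gamma$ of $R$.

Every continuous map within $\gamma$ of such a $g'$ belongs to $\mathcal P(r)$. Moreover, $d(g,g')\le r+\rho(r)+r$. Including the preliminary perturbation, the total change is at most $2\rho(r)$. It remains to choose $\psi$ and $\theta$, for a given $r'\le r/2$, so that $g'\in\mathcal G(r')$.

**Step 3: shrinking the cones.** Each $A_u$ lies in a cell and satisfies McMillan's criterion. Indeed, it is contractible, so loops sufficiently near it contract in any prescribed neighbourhood. It is negligible, so a contraction of a loop missing $A_u$ can be moved off $A_u$.

We can therefore choose $\psi$ as in Step 2 with $\operatorname{diam}\psi A_u<r'$. Call a set $W$ *small* if $\operatorname{diam}\psi W<r'$. Choose small open sets $P_u\supset A_u$. Choose $\xi>0$ so that $W$ and $g^{-1}W$ are small whenever $\operatorname{diam}W<\xi$.

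Let $V_{uv}$ be the union of the finitely many components of $P_u\cap g^{-1}P_v$ that meet $\Sigma_{uv}$. Let $\mathcal V$ consist of the sets $V_{uv}$, together with a finite cover of $M$ by connected open sets $V$ for which $V$ and $gV$ are small. Since $\Sigma_{uv}\subset V_{uv}$, Lemma 7(1) gives $h(g,\mathcal V,N)<H$. Fix $C\ge1$ and $0<H'<H$ with
$$n_j(g,\mathcal V,N)\le Ce^{H'j}\qquad(j\ge0).\tag{3}$$
The remaining problem is that the sets $V_{uv}$ may be disconnected.

**Step 4: discs.** Let $I=[0,1]$ and $\lambda=I\times\{1/3\}$. Fix a homeomorphism $b$ of $I^2$ that preserves vertical segments, is supported in a compact set $J\subset\operatorname{int}I^2$, and satisfies $b(z,1/3)=(z,2/3)$ for $1/3\le z\le2/3$. The maps $b_s=(1-s)\,\mathrm{id}+sb$, for $s\in I$, are homeomorphisms supported in $J$.

For each edge $uv$ and each pair of components of $V_{uv}$, choose points $x,x'\in\Sigma_{uv}$, one in each component. The paths $g(a_x)\cup g(a_{x'})$ and $a_{gx}\cup a_{gx'}$ both join $gx$ to $gx'$. They are homotopic in $\Delta_{uv}$ relative to their endpoints. Place the homotopy on $[1/3,2/3]^2$, and extend it to $I^2$ by nearest-point retraction. This gives a map $F_0:I^2\to\Delta_{uv}$ satisfying the following open conditions on a map $F:I^2\to O_{uv}$:

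> (4) $F(\lambda)\subset gP_u$ and $F(b\lambda)\subset P_v$, and the endpoints of $F(\lambda)$ lie in the two chosen components of $gV_{uv}$.

For each of the finitely many maps $F_0$, divide $I^2\times I$ into closed boxes $E$ on which both $F_0(z)$ and $F_0(b_sz)$ oscillate by less than $\xi/3$. Let $K$ be the total number of boxes plus $|\mathcal V|$. **Now** choose $T$ with
$$(T+1)KC^2e^{H'T}<e^{HT}.\tag{5}$$

By Lemma 2, perturb the maps $F_0$ so that their images are disjoint and their union misses its first $T$ iterates. Since $n\ge5$, we can then approximate each by a smooth embedding $F$ in the coordinates of its cell $C_{uv}$. Its normal bundle is trivial, so $F$ extends to an embedding
$$\Phi:I^2\times B^{n-2}\to O_{uv},\qquad\Phi(z,0)=F(z),$$
where $B^{n-2}$ is the closed unit ball.

Make the perturbations small and these tubes thin. Then (4) holds, the tubes are disjoint, $d(\Phi(z,y),F_0(z))<\xi/3$, and the union $Z$ of the tubes satisfies
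$$Z\cap g^jZ=\emptyset\qquad(1\le j\le T).\tag{6}$$

For $0<t<1$, put $s(y)=\max(0,1-|y|/t)$. Define $\theta$ to be the identity outside $Z$, and set
$$\theta\Phi(z,y)=\Phi(b_{s(y)}z,y).$$
This is a homeomorphism of the kind allowed in Step 2. As $t\to0$, its support shrinks towards the compact set $D=\bigcup F(J)$. This set has dimension at most two and lies in $\operatorname{int}Z$.

**Step 5: a connected cover.** Call a compact connected set $Q$ *admissible* if $g^{-1}Q$ and $\theta Q$ are small.

For each box $E$, put $Q_E=\{\Phi(z,y):(z,s(y))\in E\}$. It is connected, being the image of the product of a rectangle with a ball or a spherical shell. Both $Q_E$ and $\theta Q_E$ have diameter less than $\xi$. So, for every $t$, these sets are admissible and cover $Z$.

Choose compact sets $V^\flat\subset V$, for $V\in\mathcal V$, that cover $M$ and still satisfy (3) for $j\le T$. Removing $D$ does not disconnect any component of $gV$, because $\dim D\le n-2$. In each component we can therefore choose a compact connected set that misses $D$ and contains that component's part of $gV^\flat\setminus\operatorname{int}Z$. When $V=V_{uv}$, let these sets also contain the endpoints of the arcs $F(\lambda)$ belonging to $uv$. Those endpoints are not in $D$.

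Let $Q_V$ be the union of these compact sets, together with these arcs when $V=V_{uv}$. It is connected. Choose $t$ so small that $\theta$ fixes all the chosen compact sets pointwise. Since $\theta F(\lambda)=F(b\lambda)$, condition (4) gives
$$g^{-1}Q_{V_{uv}}\subset P_u,\qquad\theta Q_{V_{uv}}\subset P_v.$$
For the other $V$, we have $\theta Q_V=Q_V\subset gV$. Hence all $Q_V$ are admissible. The sets $g^{-1}Q_E$ and $g^{-1}Q_V$ form a cover $\mathcal W$ of $M$ with at most $K$ members.

By (6), a $\theta g$-segment of length $T$ has at most one time $i$ with $gx_i\in Z$. The parts before and after that time are $g$-segments. On those parts, $x_j\in V^\flat$ implies $x_j\in g^{-1}Q_V$. Therefore (3) and (5) give
$$n_T(\theta g,\mathcal W,N)\le(T+1)KC^2e^{H'T}<e^{HT}.$$

Enlarge the members of $\mathcal W$ slightly to connected open sets, and apply $\psi$. We obtain an $r'$-cover $\mathcal U'$ for $g'$ with $h(g',\mathcal U',\psi N)<H$. Since $\psi$ moves points by less than $r$, we have $\psi N\supset N_{a+r}\supset N_{a+2r'}$. Thus $g'\in\mathcal G(r')$. ∎

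**Proof of Theorem B.** Apply Proposition 8 with $\Lambda=M$ and $3\rho(r_0)<\delta$. As in Lemma 1, the shift on $M_G$ is conjugate to a homeomorphism arbitrarily close to $G$. ∎

**Corollary 9.** *Let $f$ be topologically stable, and let $\Lambda$ be a chain component. For some finite open cover $\mathcal U$,*
$$h_{\rm top}(f|_\Lambda)=h(f,\mathcal U,\Lambda)<\infty.$$

*Proof.* By Proposition 6, some $N_{2a}$ meets no other chain component. Choose $r_0\le a/2$ so small that Lemma 1, with $\varepsilon=a$, applies within distance $3\rho(r_0)$ of $f$. Let $\mathcal U$ be an $r_0$-cover for $f$. By Lemma 7(1), $h(f,\mathcal U,N_{2a})=h(f,\mathcal U,\Lambda)$.

For any larger $H$, take $G$ from Proposition 8 and the factor map $k$ from Lemma 1. Then $k^{-1}\Lambda\subset M_G\cap N_a^{\mathbb Z}$, so $h_{\rm top}(f|_\Lambda)\le H$. ∎

## 5. Proof of Theorem A

Let $f$ be topologically stable. It has shadowing, so $\Omega(f)=CR(f)$. By Proposition 6, it suffices to prove expansiveness on each chain component $\Lambda$.

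An orbit staying sufficiently near $\Lambda$ has both limit sets in $\Lambda$, and so lies in $\Lambda$. Thus, for small $\varepsilon$ and $F\subset\Lambda$, the maps of Proposition 5 take values in $\Lambda$. In particular, $f|_\Lambda$ has shadowing. It is also chain transitive. From now on all points belong to $\Lambda$.

Put $h=h_{\rm top}(f|_\Lambda)$, and let $s_m(\xi)$ be the largest size of an $(m,\xi)$-separated set. By Corollary 9 and a Lebesgue number, $h<\infty$ and there is $\eta>0$ with
$$s_m(\eta)\ge e^{hm}\qquad\text{for all }m.\tag{7}$$

**Claim 1.** *For each nonempty open $V\subset\Lambda$ there is $\kappa>0$ with the following property. For large $m$, any $(m,\eta/2)$-separated set $E$, each of whose points visits $V$ at most $\kappa m$ times during $[0,m)$, has size at most $e^{(h-\kappa)m}$.*

Choose $z$ and $0<\xi\le\eta/8$ with $B(z,5\xi)\subset V$. Let $\gamma$ be a shadowing constant for $\xi$. There is $\ell$ such that every point lies on a $\gamma$-cycle of length exactly $\ell$ through $z$. To see this, use chain transitivity and compactness, and take a common multiple of finitely many lengths.

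Put $t=\lceil\kappa m\rceil$. Given $x\in E$ and a $t$-element set $I\subset[0,m)$, insert such a cycle into the orbit of $x$ at each time in $I$. The resulting chain has length $m+t\ell$. It is $2\xi$-traced by a point $w$ of a fixed maximal $(m+t\ell,\xi)$-separated set.

Whenever the orbit of $w$ is within $2\xi$ of $z$, the chain is in $V$. So there are at most $t(\ell+1)$ such times, and each inserted cycle contains one. The starting times of the cycles therefore belong to a set of at most $t\ell(\ell+1)$ times determined by $w$. These starting times determine $I$. The pair $(w,I)$ determines $x$, since $4\xi\le\eta/2$. Hence
$$|E|\binom mt\le2^{t\ell(\ell+1)}s_{m+t\ell}(\xi).$$
As $\binom mt\ge(m/t)^t$, the exponential growth rate of $|E|$ is at most
$$h+\kappa\big(h\ell+\ell(\ell+1)\log2+\log\kappa\big).$$
This is less than $h-\kappa$ for small $\kappa$, proving the claim.

**Claim 2.** *If $d(f^ix,f^iy)\le\eta/4$ for all $i$, and this distance tends to zero as $|i|\to\infty$, then $x=y$.*

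We use shadowing to switch between the two orbits, as in the horseshoe constructions of [ACCV]. Suppose $d(x,y)=4\xi>0$, and let $\gamma$ be a shadowing constant for $\xi$. For large $L$ and a small neighbourhood $V$ of $f^{-L}x$, every $w\in V$ has two properties:

- $d(f^iw,f^{i-L}x)<\xi$ for $0\le i\le2L$;
- replacing $w,\dots,f^{2L}w$ by $f^{-L}y,\dots,f^Ly$ in the orbit of $w$ gives a $\gamma$-pseudo-orbit.

By (7) and Claim 1, for large $m$ there are at least $e^{hm}/2$ points that are $(m,\eta)$-separated and visit $V$ more than $\kappa m$ times during $[0,m)$. For each, choose $v=\lfloor\kappa m/(2L+2)\rfloor$ visits at least $2L+2$ apart. Make the replacement at an arbitrary subset of these visits, and $\xi$-trace the result.

Different subsets for the same point give pseudo-orbits more than $3\xi$ apart at some time in $[0,m+L)$. Each tracing orbit stays within $\eta/4+2\xi\le3\eta/8$ of the original orbit, so different original points also give $\xi$-separated tracing orbits. Therefore
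$$s_{m+L}(\xi)\ge e^{hm}2^{v-1}.$$
The right side has growth rate greater than $h$, a contradiction.

**Claim 3.** *There are a periodic point $p$ and $0<c\le\eta/16$ such that $p$ is the only point that $c$-traces $(f^ip)_{i\in\mathbb Z}$.*

Put $\varepsilon=\eta/16$. Take $\pi:X(F,\delta)\to\Lambda$ from Proposition 5, with $F$ so dense that every orbit is uniformly within $\varepsilon$ of a member of $X(F,\delta)$. The image of $\pi$ is closed and invariant, and $2\varepsilon$-traces every orbit. By (7), it contains $(m,\eta/2)$-separated sets of size at least $e^{hm}$. By Claim 1 it meets every nonempty open set. Thus $\pi$ is onto.

Let $p$ be the image of a periodic sequence. We show that at most $|F|^2$ points $\varepsilon$-trace its orbit. Otherwise, lift $|F|^2+1$ such points. Two of the lifts, $\sigma$ and $\sigma'$, agree at both $-k$ and $k$ for infinitely many $k$. For these $k$, let $\sigma^k\in X(F,\delta)$ equal $\sigma'$ on $[-k,k]$ and $\sigma$ elsewhere.

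The orbits of $\pi\sigma^k$ and $\pi\sigma$ stay within $3\varepsilon$ and $\varepsilon$, respectively, of the orbit of $p$. They are asymptotic to each other in both directions, by continuity of $\pi$. Claim 2 gives $\pi\sigma^k=\pi\sigma$. In the limit $\pi\sigma'=\pi\sigma$, a contradiction. The set of tracing points is therefore finite, and decreasing the tracing constant proves the claim.

**Conclusion.** Call a bi-infinite sequence *anchored* if each of its two tails eventually follows the periodic orbit of $p$, with any phase. By Claim 3 and compactness, an orbit that $c$-traces an anchored sequence is asymptotic to both tails. By Claim 2, an anchored sequence is thus $c$-traced by at most one point.

Apply Proposition 5 with accuracy $c$, obtaining a new $\delta$. Choose $0<\zeta\le c/3$ so that every sequence uniformly within $3\zeta$ of an orbit is a $\delta$-pseudo-orbit. Take a finite $\zeta$-net $F\subset\Lambda$ containing the orbit of $p$, and the corresponding map $\pi$.

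Suppose $d(f^ix,f^iy)\le\zeta$ for all $i$. Choose $\sigma\in F^{\mathbb Z}$ uniformly within $\zeta$ of the orbit of $x$. For each $k$, use chain transitivity to extend $f^{-k}y,\dots,f^ky$ to an anchored pseudo-orbit. Make it fine enough to be $\min(\zeta,1/k)$-traced by a point $y_k$.

Define $\sigma^k$ to equal $\sigma$ on $[-k,k]$. Elsewhere, replace each term of this pseudo-orbit by a nearest point of $F$. Then $\sigma^k$ is anchored and is within $3\zeta$ of the orbit of $y_k$. So $\sigma^k\in X(F,\delta)$, and both $y_k$ and $\pi\sigma^k$ $c$-trace it. Hence $\pi\sigma^k=y_k$.

Letting $k\to\infty$ gives $\pi\sigma=y$. The same argument, with $x$ in place of $y$ and the same $\sigma$, gives $\pi\sigma=x$. Thus $x=y$, and $f|_\Lambda$ is expansive.

This proves part 1 of Theorem A. Part 2 follows from part 1, Proposition 5 and Walters' theorem. ∎

## 6. Proof of Theorem C

**Sufficiency.** Given $\varepsilon>0$, take $\varphi$ and $\eta\le\varepsilon$ from approximate expansiveness. For a sufficiently close action $S$, every $S$-orbit is $\eta/2$-traced. The set of pairs $(x,y)$ such that $y$ $\eta/2$-traces the $S$-orbit of $x$ is compact and invariant. On this set, $\varphi(y)$ depends only on $x$. The resulting map $x\mapsto\varphi(y)$ has closed graph, so it is continuous. It is equivariant and within $2\varepsilon$ of the identity.

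**Necessity on the Cantor set.** Let the action be topologically stable, and fix $\varepsilon>0$. Choose a clopen partition $\mathcal A$ of very small mesh, less than $\varepsilon$. Let $Y\subset\mathcal A^\Gamma$ consist of the families $(A_s)$ with $aA_s\cap A_{as}\ne\emptyset$ for all $s$ and all generators $a$. The group acts on $Y$ by $(tA)_s=A_{st}$, and itineraries give a continuous equivariant map $\iota:X\to Y$.

Let $C$ be a Cantor set with the trivial action. For each $A\in\mathcal A$, the set $\{(A_s)\in Y:A_1=A\}\times C$ is a Cantor set, and we identify it with $A$. This transfers the action on $Y\times C$ to an action on $X$, which is close to the original one when the mesh is small.

Apply stability and restrict the semiconjugacy to one slice $Y\times\{c\}$. We obtain a continuous equivariant map $\pi:Y\to X$ such that $\pi((A_s))$ is within $2\varepsilon$ of every point of $A_1$.

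Sufficiently fine pseudo-orbits have itineraries in $Y$, so they are $2\varepsilon$-traced. The map $\varphi=\pi\iota$ is equivariant and within $2\varepsilon$ of the identity. It identifies points with sufficiently close orbits, because they have the same itinerary. ∎

Theorem C strictly weakens the hypotheses of [CL]. For a Cantor set $C$, the shift on $C^\Gamma$ has shadowing and is not expansive. It is approximately expansive, by coordinatewise retraction of $C$ onto a fine finite subset. For $\Gamma=\mathbb Z$ this shift is mixing, so the manifold hypothesis cannot be dropped from either part of Theorem A.

## References

- [ACCV] A. Artigue, B. Carvalho, W. Cordeiro, J. Vieitez, *Beyond topological hyperbolicity: the L-shadowing property*, J. Differential Equations 268 (2020).
- [AH] N. Aoki, K. Hiraide, *Topological Theory of Dynamical Systems*, North-Holland, 1994.
- [AHK] E. Akin, M. Hurley, J. Kennedy, *Dynamics of topologically generic homeomorphisms*, Mem. Amer. Math. Soc. 164 (2003).
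- [An] F. D. Ancel, *An alternative proof of M. Brown's theorem on inverse sequences of near homeomorphisms*, Lecture Notes in Math. 1283, Springer, 1987.
- [B] M. Brown, *Some applications of an approximation theorem for inverse limits*, Proc. Amer. Math. Soc. 11 (1960), 478–483.
- [BM] M. Barge, J. Martin, *The construction of global attractors*, Proc. Amer. Math. Soc. 110 (1990).
- [CCP] T. Ceccherini-Silberstein, M. Coornaert, X. K. Phung, *Topological stability of semigroup actions and shadowing*, arXiv:2502.07984.
- [CL] N.-P. Chung, K. Lee, *Topological stability and pseudo-orbit tracing property of group actions*, arXiv:1611.08994.
- [DV] R. Daverman, G. Venema, *Embeddings in Manifolds*, Amer. Math. Soc., 2009.
- [Hi] K. Hiraide, *Expansive homeomorphisms with the pseudo-orbit tracing property of $n$-tori*, J. Math. Soc. Japan 41 (1989).
- [Hu] M. Hurley, *Consequences of topological stability*, J. Differential Equations 54 (1984).
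- [K] N. Kawaguchi, *On the topological stability and shadowing in zero-dimensional spaces*, arXiv:1805.10098.
- [Me] T. Meyerovitch, *Pseudo-orbit tracing and algebraic actions of countable amenable groups*, Ergodic Theory Dynam. Systems 39 (2019).
- [Mo] K. Moriyasu, *The topological stability of diffeomorphisms*, Nagoya Math. J. 123 (1991).
- [S] D. Sullivan, *Hyperbolic geometry and homeomorphisms*, in *Geometric Topology*, Academic Press, 1979.
- [SS] M. Shub, D. Sullivan, *Homology theory and dynamical systems*, Topology 14 (1975).
- [TV] P. Tukia, J. Väisälä, *Lipschitz and quasiconformal approximation and extension*, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303–342.
- [W] P. Walters, *On the pseudo orbit tracing property and its relationship to stability*, Lecture Notes in Math. 668, Springer, 1978.
- [Y] K. Yano, *Topologically stable homeomorphisms of the circle*, Nagoya Math. J. 79 (1980).
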